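\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\ZZ}{\mathrm{Z}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Pro-$p$ groups with a Schreier-type index formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime. For every $n\geq1$ we determine the finitely generated pro-$p$ groups $G$ in which all open subgroups $H$ satisfy $d(H)-n=|G:H|(d(G)-n)$. This settles a question of Iwasawa. We also show that, if $d(N)$ is a linear function of $|G:N|$ up to an error $o(\log|G:N|)$ for small open normal subgroups $N$, then $G$ is $p$-adic analytic, virtually free or virtually Demushkin. The logarithmic threshold is sharp.
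\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, and write $d(G)$ for the least number of topological generators of a pro-$p$ group $G$. For $n\in\N$, a finitely generated pro-$p$ group $G$ is said to lie in the class $\mathscr{E}_n$ if
\begin{equation}\tag{$*$}\label{equ:star}
d(H)-n=|G:H|\,(d(G)-n)\quad\text{whenever $H$ is open in $G$.}
\end{equation}
For $n=1$ this is Schreier's index formula. Iwasawa asked for a description of the classes $\mathscr{E}_n$ with $n\geq2$; see \cite{DuLa}. In this paper we answer his question in full.

\begin{thm}\label{thm:main}
Let $n\in\N$. A non-trivial finitely generated pro-$p$ group $G$ lies in $\mathscr{E}_n$ precisely in the following cases:
\begin{enumerate}
\item $n=1$ and $G$ is a free pro-$p$ group;
\item $n=2$ and $G$ is a Demushkin group;
\item $G\cong\Z_p\ltimes\Z_p^{n-1}$, where a generator of the first factor acts as a scalar $\lambda$, with $\lambda\in\{1\}\cup\{1+p^s\mid s\geq1\}$ for odd $p$, and $\lambda\in\{\pm1\}\cup\{\pm(1+2^s)\mid s\geq2\}$ for $p=2$;
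\item $n=2$, $p=3$ and $G\cong\langle\omega\rangle\ltimes\Z_3[\omega]$, where $\omega$ is a primitive cube root of unity acting by multiplication.
\end{enumerate}
In particular, for $n\geq3$ every group in $\mathscr{E}_n$ is $p$-adic analytic.
\end{thm}

Recall that $G$ is \emph{Demushkin} if $\HH^2(G,\F_p)$ is one-dimensional and the cup product on $\HH^1(G,\F_p)$ is non-degenerate. The only finite example is $C_2$. The infinite ones are the Poincar\'e groups of dimension~$2$; they are torsion-free and lie in $\mathscr{E}_2$. See \cite[I.4.5]{Se} and \cite{DuLa}.

The class $\mathscr{E}_1$ is known to consist of the free groups \cite{Lu}. Dummit and Labute \cite{DuLa} showed that the \emph{one-relator} groups in $\mathscr{E}_2$ are the Demushkin groups. Following work of Snopce \cite{Sn} on the case $n=3$, Klopsch and Snopce \cite[Theorem~1.1]{KlSn} proved that the groups in $\mathscr{E}_n$ with $d(G)=n$ are exactly those in (3) and (4). This covers the infinite $p$-adic analytic groups, and we use their result as it stands. Our contribution to Theorem~\ref{thm:main} is the case $d(G)\neq n$, where we assume nothing about relations, torsion or cohomological dimension.

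\smallskip

It turns out that even a rough approximation to \eqref{equ:star} determines the structure of $G$. The \emph{rank gradient} of an infinite finitely generated pro-$p$ group $G$ is
\[
\beta=\beta(G):=\inf_{H\text{ open}}\frac{d(H)-1}{|G:H|}\geq0 .
\]

\begin{thm}\label{thm:gap}
Let $G$ be a finitely generated pro-$p$ group with rank gradient $\beta>0$ which is neither virtually free nor virtually Demushkin. Then there is $c>0$ such that every neighbourhood of $1$ contains an open normal subgroup $N$ of $G$ with
\[
d(N)\geq\beta\,|G:N|+\exp\big((\log|G:N|)^c\big).
\]
\end{thm}

For comparison, Ab\'ert, Jaikin-Zapirain and Nikolov \cite{AJN} characterise virtually free discrete groups by the vanishing of the analogous error term along normal chains. For $\beta=0$ there is a logarithmic gap, which goes back to Shalev \cite{Sh}. Combining it with Theorem~\ref{thm:gap}, we obtain a sharp statement for all rank gradients.

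\begin{cor}\label{cor:gap}
For an infinite finitely generated pro-$p$ group $G$ put
\[
\kappa(G):=\limsup_{N\to1}\frac{d(N)-\beta(G)\,|G:N|}{\log_p|G:N|},
\]
where $N$ runs through the open normal subgroups. If $G$ is $p$-adic analytic, virtually free or virtually Demushkin, then $\kappa(G)=0$. Otherwise $\kappa(G)\geq1$, and the value $1$ is attained for every $p$.
\end{cor}

We do not know whether the last term in Theorem~\ref{thm:gap} can be replaced by a fixed power of $|G:N|$.

\smallskip

The proofs run as follows. A class $e\in\HH_2(H,\F_p)$ defines, via the cup product, a bilinear form on $\HH^1(H,\F_p)$. We call $e$ essential if, under transfer to smaller open subgroups, the rank of this form grows linearly with the index. Proposition~\ref{pro:monotone} shows that this happens as soon as the rank exceeds twice the error term $d(H)-1-\beta|G:H|$. There are then three cases. Without essential classes, the cup product has a large radical, and the error term, unless it is zero, grows quickly along a suitable chain of subgroups. Two independent essential classes give rise to very many such classes further down, and again the error term becomes large. In the remaining case an essential class behaves like the fundamental class of a surface, and $G$ is virtually Demushkin.

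The idea of relating the cup product to generating numbers of subgroups of index $p$ is due to Dummit and Labute \cite{DuLa}. Our use of the Zassenhaus filtration is modelled on Jaikin-Zapirain's bound for the subgroup growth of Golod--Shafarevich groups \cite[Appendix~B]{Er}.

\bigskip

\noindent\textit{Notation.} We put $k:=\F_p$. Subgroups are closed, maps are continuous, and dimensions are taken over $k$. We abbreviate $\HH^i(H):=\HH^i(H,k)$, so that $d(H)=\dim\HH^1(H)$, and we write $\ZZ^1(H,V)$ for the space of $1$-cocycles. The Frattini subgroup of $H$ is $\Phi(H)$, and $D_i(H)$ is the $i$th term of the Zassenhaus filtration; see \cite[Chapters 11 and 12]{DDMS}.

\section{The defect and preliminaries}

In this section and the next, $G$ is an infinite finitely generated pro-$p$ group of rank gradient $\beta$, and $H$, $K$ are open subgroups. The \emph{defect} of $H$ is
\[
\delta(H):=d(H)-1-\beta|G:H|.
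\]
Schreier's inequality $d(K)-1\leq|H:K|(d(H)-1)$ gives
\begin{equation}\label{equ:schreier}
0\leq\delta(K)\leq|H:K|\,\delta(H)\ \text{ for $K\leq H$},\qquad\lim_{K\to1}\frac{\delta(K)}{|G:K|}=0.
\end{equation}
For a finite $kH$-module $V$ we set
\[
\delta_H(V):=\dim\ZZ^1(H,V)-(1+\beta|G:H|)\dim V.
\]
As $\dim\ZZ^1(H,V)=\dim\HH^1(H,V)-\dim V^H+\dim V$, Shapiro's lemma yields $\delta_H(k[H/K])=\delta(K)$ for $K\leq H$. Under the Shapiro isomorphism $\HH^*(H,k[H/K])\cong\HH^*(K)$, the augmentation $k[H/K]\to k$ induces the corestriction.

Part (ii) of the next lemma is a form of the familiar monotonicity of normalised Betti numbers in $p$-towers; cf.\ \cite{BLLS}.

\begin{lem}\label{lem:defect}
Let $V$ be a finite $kH$-module with composition series $0=X_0<\dots<X_m=V$, and let $U_i\leq\HH^1(H)$ be the image of $\HH^1(H,X_i)$ in $\HH^1(H,X_i/X_{i-1})=\HH^1(H)$. Then
\begin{enumerate}
\item[(i)] $\delta_H(V)=m\,\delta(H)-\sum_{i=1}^m\codim U_i$;
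\item[(ii)] $\delta_H(V)\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
The functor $\ZZ^1(H,-)$ is left exact, and $\ZZ^1(H,k)=\HH^1(H)$. Hence $\dim\ZZ^1(H,V)=\sum_i\dim U_i$, which gives (i).

Choose an open normal subgroup $N$ of $H$ acting trivially on $V$. The module $V\otimes k[H/N]$ is free of rank $m$ over $k[H/N]$, and it has a filtration with $|H:N|$ factors isomorphic to $V$. By left exactness,
\[
|H:N|\,\delta_H(V)\geq\delta_H(V\otimes k[H/N])=m\,\delta(N)\geq0.\qedhere
\]
\end{proof}

For $\chi\in\HH^1(H)$ we put $r(\chi):=\dim(\chi\cup\HH^1(H))$. We call $\chi$ \emph{liftable} if it is the reduction of a homomorphism $H\to\Z/p^2\Z$.

\begin{lem}\label{lem:cyclic}
Let $0\neq\chi\in\HH^1(H)$ and $K:=\ker\chi$.
\begin{enumerate}
\item[(i)] We have $r(\chi)\leq2\delta(H)$.
\item[(ii)] If $r(\chi)\geq1$ and $\cores\HH^1(K)$ has codimension $1$ in $\HH^1(H)$, then $d(K)-2=p\,(d(H)-2)$.
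\item[(iii)] If $r(\chi)=0$ and $\chi$ is liftable, then $\delta(K)\geq\frac32\delta(H)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $q:=p$ for (i) and (ii), and $q:=p^2$ for (iii). Let $\tilde\chi\colon H\to\Z/q\Z$ reduce to $\chi$. For $1\leq j\leq q$, let $h\in H$ act on $V_j:=k[u]/(u^j)$ as $(1+u)^{\tilde\chi(h)}$, and let $r_j$ be the codimension of the image of $\HH^1(H,V_j)\to\HH^1(H,V_1)$. Since $V_{j+1}\to V_1$ factors through $V_j$, we have $0=r_1\leq r_2\leq\dots\leq r_q$. The submodules $u^{j-i}V_j\cong V_i$ form a composition series of $V_j$, so Lemma~\ref{lem:defect} gives
\[
f(j):=\delta_H(V_j)=\sum_{i=1}^j(\delta(H)-r_i)\geq0 .
\]
In particular $f$ is concave.

The connecting map for $0\to k\to V_2\to k\to0$ is, up to sign, the cup product with $\chi$; thus $r_2=r(\chi)$. Moreover $V_p\cong k[H/K]$, so that $f(p)=\delta(K)$ and $r_p=\codim\cores\HH^1(K)$.

Now (i) is the inequality $f(2)\geq0$. In (ii) we have $r_2=\dots=r_p=1$, whence $\delta(K)=p\,\delta(H)-(p-1)$; this is the claimed formula. In (iii) we have $f(2)=2\delta(H)$ and $f(p^2)\geq0$, and concavity gives
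\[
\delta(K)=f(p)\geq\frac{p^2-p}{p^2-2}\,f(2)\geq\tfrac32\,\delta(H).\qedhere
\]
\end{proof}

The last lemma of this section provides many liftable characters. The determinant identity in its proof is due to Wiebe \cite{Wi}.

\begin{lem}\label{lem:lift}
The liftable characters form a subspace of codimension at most $p\,\delta(H)$ in $\HH^1(H)$.
\end{lem}

\begin{proof}
Put $d:=d(H)$. Choose generators $x_1,\dots,x_d$ of $H$ whose images decompose $H/[H,H]$ into a direct product of procyclic groups, numbered so that the factors of order $p$ are the first $t$. The codimension in question is $t$, and we may assume $t\geq1$. Let $F$ be the free pro-$p$ group on $x_1,\dots,x_d$. The kernel of $F\to H$ contains elements $\rho_i\in x_i^p[F,F]$ for $1\leq i\leq t$.

Let $R:=k[[y_1,\dots,y_t]]$, and define $\theta\colon F\to R^*$ by $\theta(x_i)=1+y_i$ for $i\leq t$ and $\theta(x_i)=1$ for $i>t$. For $l\leq t$, let $\partial_l\colon F\to R$ be the cocycle, with respect to $\theta$, which takes the value $1$ on $x_l$ and $0$ on the other generators. Then $\sum_l y_l\,\partial_l=\theta-1$, since both sides are cocycles which agree on the generators. Hence the $t\times t$ matrix $J:=(\partial_l\rho_i)_{i,l}$ satisfies $\sum_l J_{il}y_l=y_i^p$. We claim that
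\begin{equation}\label{equ:wiebe}
\det J\equiv(y_1\cdots y_t)^{p-1}\mod(y_1^p,\dots,y_t^p).
\end{equation}
Indeed, consider the Koszul complex of $y_1,\dots,y_t$ over $R$, with generators $\epsilon_1,\dots,\epsilon_t$. It is exact in positive degrees. The elements $z_i:=\sum_lJ_{il}\epsilon_l$ and $z_i':=y_i^{p-1}\epsilon_i$ have the same differential $y_i^p$, so they differ by a boundary. Modulo $(y_1^p,\dots,y_t^p)$ they are homologous cycles, and hence so are $z_1\wedge\dots\wedge z_t$ and $z_1'\wedge\dots\wedge z_t'$. There are no non-zero boundaries in degree $t$, and \eqref{equ:wiebe} follows.

Let $g$ be the homogeneous part of degree $t(p-1)$ of $\det J$. The only monomial of this degree with non-zero sum over $k^t$ is $(y_1\cdots y_t)^{p-1}$. Thus \eqref{equ:wiebe} shows that $g(a)\neq0$ for some $a\in k^t$. Substituting $y_i=a_iu$, we obtain from $J$ a matrix $J_a$ over $k[[u]]$ whose determinant has valuation at most $t(p-1)$.

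Make $V:=k[u]/(u^p)$ into an $H$-module by letting $x_i$ act as $1+a_iu$ for $i\leq t$, and trivially for $i>t$. The cokernel of $J_a$ on $V^t$ has dimension at most $t(p-1)$, so its image has dimension at least $t$. Therefore the linear map
\[
\ZZ^1(F,V)\cong V^d\to V^t,\qquad c\mapsto(c(\rho_1),\dots,c(\rho_t)),
\]
whose restriction to the first $t$ coordinates is $J_a$, has rank at least $t$. Its kernel contains $\ZZ^1(H,V)$. By Lemma~\ref{lem:defect}(ii) we conclude that $0\leq\delta_H(V)\leq p\,\delta(H)-t$.
\end{proof}

\section{Essential classes}

We identify $\HH_2(H)$ with the dual space of $\HH^2(H)$. Each $e\in\HH_2(H)$ defines a bilinear form
\[
b_e(\chi,\psi):=e(\chi\cup\psi)
\]
on $\HH^1(H)$, whose left and right radicals coincide by graded commutativity. We write $\rk(e)$ for the rank of $b_e$. For $K\leq H$, the transfer of $e$ is $e_K:=e\circ\cores\in\HH_2(K)$.

\begin{pro}\label{pro:monotone}
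For $K\leq H$ and $e\in\HH_2(H)$ we have
\[
\rk(e_K)-2\delta(K)\geq|H:K|\,\big(\rk(e)-2\delta(H)\big).
\]
\end{pro}

\begin{proof}
Put $m:=|H:K|$. Equip $V:=k[H/K]$ with the $H$-invariant form for which the cosets are orthonormal. This form is pointwise multiplication followed by augmentation. Hence, under the Shapiro isomorphism, $b_{e_K}$ becomes the form $B(x,y):=e(x\cup y)$ on $\HH^1(H,V)$, where the cup product is taken with respect to $V\times V\to k$.

Let $0=X_0<\dots<X_m=V$ be a composition series. The orthogonal complements $X_i^\perp$ form a second one. Let $U_i,U_i'\leq\HH^1(H)$ be the subspaces attached by Lemma~\ref{lem:defect} to the factors $X_i/X_{i-1}$ and $X_{i-1}^\perp/X_i^\perp$. These two factors are dual to each other, and we identify them with $k$ accordingly.

Consider the pairing induced by $B$ on $\HH^1(H,X_i)\times\HH^1(H,X_{l-1}^\perp)$. It is zero for $i<l$. For $i=l$ it is the pull-back of the restriction of $b_e$ to $U_i\times U_i'$, and so has rank
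\[
m_i\geq\rk(e)-\codim U_i-\codim U_i'.
\]
For each $i$, choose $m_i$ elements of $\HH^1(H,X_i)$ and $m_i$ elements of $\HH^1(H,X_{i-1}^\perp)$ with invertible Gram matrix. The Gram matrix of all the chosen elements is block triangular, hence invertible. Applying Lemma~\ref{lem:defect}(i) to both series, we get
\[
\rk(e_K)\geq\sum_im_i\geq m\rk(e)-2\big(m\,\delta(H)-\delta(K)\big).\qedhere
\]
\end{proof}

Thus $(\rk(e_K)-2\delta(K))/|G:K|$ can only increase as $K$ shrinks, and it is bounded by $d(G)$. In view of \eqref{equ:schreier}, the \emph{weight}
\[
w(e):=\lim_{K\to1}\frac{\rk(e_K)}{|G:K|}
\]
exists and satisfies
\begin{equation}\label{equ:weight}
|G:H|\,w(e)\geq\rk(e)-2\delta(H).
\end{equation}
Both $\rk$ and $w$ are subadditive, and they are invariant under non-zero scalars and under conjugation by elements of $G$. Moreover $w(e_K)=w(e)$.

We call $e$ \emph{essential} if $w(e)>0$. A finite-dimensional subspace of $\HH_2(H)$ is \emph{essential} if all its non-zero elements are. The transfer of an essential subspace to a smaller open subgroup is essential and has the same dimension.

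\begin{lem}\label{lem:upper}
Let $S\leq\HH_2(H)$ have finite dimension $m$, and suppose that $\rk(e)\geq m$ for all non-zero $e\in S$. Then $m\leq2\delta(H)$.
\end{lem}

\begin{proof}
We may assume $m\geq1$. The radicals of the $p^m-1$ non-zero elements of $S$ have index at least $p^m$ in $\HH^1(H)$, so some $\chi$ lies in none of them. Then $S$ embeds into the dual of $\chi\cup\HH^1(H)$, and $m\leq r(\chi)\leq2\delta(H)$ by Lemma~\ref{lem:cyclic}(i).
\end{proof}

Next we construct new classes from given ones. Let $K$ be normal in $H$, put $Q:=H/K$, and let $I$ be the augmentation ideal of $kQ$. Right multiplication by $\mu\in kQ$ induces an endomorphism of $\HH^2(H,kQ)\cong\HH^2(K)$, which we also denote by $\mu$; the elements of $Q$ act in this way by conjugation. Put $\Gamma_j:=I^j/I^{j+1}$ and $\ell_j:=\dim\Gamma_j$.

Fix $j\geq1$. A linear map $\varphi\colon\Gamma_j\to\HH_2(H)$ defines a functional $c\otimes\mu\mapsto\varphi(\mu)(c)$ on $\HH^2(H,\Gamma_j)=\HH^2(H)\otimes\Gamma_j$. We call $\varphi$ \emph{admissible} if this functional kills the image of the connecting map
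\[
\HH^1(H,kQ/I^j)\to\HH^2(H,\Gamma_j)
\]
belonging to $0\to\Gamma_j\to kQ/I^{j+1}\to kQ/I^j\to0$.

\begin{lem}\label{lem:new}
If $\varphi$ is admissible, then there is $\tilde e\in\HH_2(K)$ with
\[
\tilde e\circ\mu=\varphi(\mu+I^{j+1})_K\quad\text{for all $\mu\in I^j$.}
\]
\end{lem}

\begin{proof}
The functional defined by $\varphi$ factors through the image of $\HH^2(H,\Gamma_j)$ in $\HH^2(H,kQ/I^{j+1})$. Extend it linearly to the latter space, and let $\tilde e$ be its pull-back to $\HH^2(H,kQ)$. For $\mu\in I^j$, the map $kQ\to kQ/I^{j+1}$, $x\mapsto x\mu$, is the augmentation followed by $1\mapsto\mu+I^{j+1}\in\Gamma_j$. The augmentation induces the corestriction, and the formula follows.
\end{proof}

\begin{cor}\label{cor:new}
Let $S\leq\HH_2(H)$ be essential of dimension $m$, and let $j\geq1$. Then there is an essential subspace $S'\leq\HH_2(K)$ with
\[
\dim S'\geq m\,\ell_j-d(H)\,(\ell_0+\dots+\ell_{j-1})
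\]
such that each non-zero $e'\in S'$ satisfies $\rk(e')\geq2^{-j}\rk(e_K)$ for some non-zero $e\in S$.
\end{cor}

\begin{proof}
Since $\dim\HH^1(H,kQ/I^j)\leq d(H)\dim kQ/I^j$, the admissible maps $\varphi\colon\Gamma_j\to S$ form a space of at least the stated dimension. Apply Lemma~\ref{lem:new} to a basis of this space and extend linearly to a map $\varphi\mapsto\tilde e$. Let $S'$ be its image.

If $\varphi\neq0$, then $e:=\varphi(\mu+I^{j+1})\neq0$ for some $\mu=(g_1-1)\cdots(g_j-1)$ with $g_i\in Q$. Hence $e_K=\tilde e\circ\mu$ is a signed sum of $2^j$ conjugates of $\tilde e$. This gives $\rk(\tilde e)\geq2^{-j}\rk(e_K)$ and $w(\tilde e)\geq2^{-j}w(e)>0$. In particular $\varphi\mapsto\tilde e$ is injective.
\end{proof}

\section{The classification and the gap -- proofs of the main results}

The first three subsections treat the three cases described in the introduction. There $G$ is a finitely generated pro-$p$ group with $\beta>0$, so that $d(H)\to\infty$ as $|G:H|\to\infty$.

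\subsection{} We begin with subgroups that carry no essential class. The bound for $\dim W$ below is a crude analogue of Vaughan-Lee's theorem on groups of bounded breadth \cite{Va}.

\begin{pro}\label{pro:none}
Let $H$ be an open subgroup such that $\HH_2(H)$ contains no essential class and $d(H)>48\,\delta(H)^4+p\,\delta(H)$. Then $H$ has a subgroup $K$ of index $p$, normalised by the normaliser of $H$ in $G$, with $\delta(K)\geq\frac32\delta(H)$.
\end{pro}

\begin{proof}
Put $r:=\lfloor2\delta(H)\rfloor$. By \eqref{equ:weight} and Lemma~\ref{lem:cyclic}(i), we have $\rk(e)\leq r$ and $r(\chi)\leq r$ for all $e\in\HH_2(H)$ and $\chi\in\HH^1(H)$.

Consider families $(\chi_i,\psi_i)_{1\leq i\leq s}$ in $\HH^1(H)$ such that the products $\chi_i\cup\psi_i$ are linearly independent and $\chi_i\cup\psi_l=0$ for $i\neq l$. For any such family, $s\leq r(\chi_1+\dots+\chi_s)\leq r$. Fix a maximal one. The elements of $\HH^1(H)$ which annihilate all $\chi_i$ and $\psi_i$ form a subspace $U$ of codimension at most $2r^2$. By maximality, $U\cup U$ lies in the span of the $\chi_i\cup\psi_i$. The span $W$ of all products of two elements of $\HH^1(H)$ is generated by $U\cup U$ and the spaces $\xi\cup\HH^1(H)$, where $\xi$ runs through a basis of a complement of $U$. Hence $\dim W\leq r+2r^3\leq3r^3$.

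It follows that $\{\chi\mid r(\chi)=0\}$ is the intersection of the radicals of at most $3r^3$ forms $b_e$. Its codimension is therefore at most $3r^4\leq48\,\delta(H)^4$. By Lemma~\ref{lem:lift}, the liftable $\chi$ with $r(\chi)=0$ form a non-zero subspace. The normaliser of $H$ acts on this subspace as a $p$-group and so fixes some $\chi\neq0$. By Lemma~\ref{lem:cyclic}(iii), $K:=\ker\chi$ has the required properties.
\end{proof}

\subsection{} Next we suppose that essential classes exist, but are scarce.

\begin{pro}\label{pro:one}
Suppose that no open subgroup of $G$ carries an essential subspace of dimension $2$. If $H$ is open and $\HH_2(H)$ contains an essential class $e$, then $H$ is a Demushkin group.
\end{pro}

\begin{proof}
First we show that $b_e$ is non-degenerate. Otherwise, take $\chi\neq0$ in its radical, put $K:=\ker\chi$, and let $g$ generate $Q=H/K$. For $j=1$, the image of the connecting map is $(\chi\cup\HH^1(H))\otimes\Gamma_1$. So the map $\varphi\colon\Gamma_1\to\HH_2(H)$ with $g-1\mapsto e$ is admissible. Lemma~\ref{lem:new} gives $\tilde e$ with $\tilde e\circ(g-1)=e_K$, while $e_K\circ(g-1)=0$. For every $a\in k$ we obtain $2w(\tilde e+ae_K)\geq w(e_K)>0$. Thus $\tilde e$ and $e_K$ span an essential subspace of dimension $2$, a contradiction.

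The same argument shows that $b_{e_L}$ is non-degenerate for every open $L\leq H$. Let $0\neq\chi\in\HH^1(L)$ and $K:=\ker\chi$. Then $r(\chi)\geq1$, and the projection formula gives
\[
b_{e_K}(\res\psi,\eta)=b_{e_L}(\psi,\cores\eta)\quad\text{for $\psi\in\HH^1(L)$, $\eta\in\HH^1(K)$.}
\]
Both forms are non-degenerate, so the orthogonal complement of $\cores\HH^1(K)$ is $\ker(\res)=k\chi$. By Lemma~\ref{lem:cyclic}(ii), $d(K)-2=p\,(d(L)-2)$. Induction on the index shows that $H\in\mathscr{E}_2$.

Write $H=F/R$ with $F$ free and $R\leq\Phi(F)$. The transgression identifies $\HH_2(H)$ with $R/R^p[R,F]$. Let $\rho\in R$ represent $e$, and let $D$ be the quotient of $F$ by the normal closure of $\rho$. Evaluation at $\rho$ embeds $\HH^2(D)$ into $k$, and by naturality of the transgression the composite $\HH^2(H)\to\HH^2(D)\to k$ is $e$. Hence $\HH^2(D)\cong k$, and the cup product on $\HH^1(D)=\HH^1(H)$ is $b_e$. Thus $D$ is a Demushkin group, and $D\in\mathscr{E}_2$.

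Let $Z$ be the kernel of $D\to H$. Both groups lie in $\mathscr{E}_2$ and $d(D)=d(H)$. So every open subgroup $M$ of $D$ containing $Z$ satisfies $d(M)=d(M/Z)$, that is, $Z\leq\Phi(M)$. By induction, $Z$ lies in every term of the Frattini series of $D$. Hence $Z=1$ and $H\cong D$.
\end{proof}

\subsection{} In the third case we apply Corollary~\ref{cor:new} along the Zassenhaus filtration.

\begin{pro}\label{pro:two}
Suppose that some open subgroup of $G$ carries an essential subspace of dimension $2$. Then there is $c>0$ such that $\delta(N)\geq\exp((\log|G:N|)^c)$ for arbitrarily small open normal subgroups $N$ of $G$.
\end{pro}

\begin{proof}
By transfer we may assume that the given subgroup $H_0$ has $d(H_0)\geq6$. Corollary~\ref{cor:new}, applied to $\Phi(H_0)$ with $j=1$, gives an essential subspace of dimension at least $2d(H_0)-d(H_0)\geq6$. Transferring again, we find an open normal subgroup $H$ of $G$ and an essential subspace $S\leq\HH_2(H)$ such that
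\[
\dim S=6,\qquad d:=d(H)\geq64,\qquad1+\beta|G:H|\geq d/2 .
\]

Put $a_i:=\dim D_i(H)/D_{i+1}(H)$; note that $a_i\leq d^i$. By Jennings' theorem \cite[Chapter~12]{DDMS}, the numbers $\ell_j$ belonging to $Q=H/D_{\nu+1}(H)$ have generating polynomial
\[
P_\nu(x):=\sum_j\ell_jx^j=\prod_{i\leq\nu}\big(1+x^i+\dots+x^{(p-1)i}\big)^{a_i}.
\]
The infinite product $P(x)$ is the corresponding series for the augmentation ideal $\mathfrak{I}$ of $\Lambda:=k[[H]]$.

Put $L_j:=\dim\Lambda/\mathfrak{I}^j$, and let $V$ be the dual of the right module $\Lambda/\mathfrak{I}^j$. Then $\ZZ^1(H,V)\cong\Hom_\Lambda(\mathfrak{I},V)$ is dual to $\mathfrak{I}/\mathfrak{I}^{j+1}$. Lemma~\ref{lem:defect}(ii) gives $L_{j+1}-1\geq(d/2)L_j$. Consequently $P(x)$ diverges for $2/d<x<1$. As $P(x)\leq\prod_i(1-x^i)^{-a_i}$, so does $\sum_ia_ix^i$. Hence $a_\nu\geq(d/3)^\nu$ for infinitely many $\nu$.

Let $\nu$ be a large index of this kind. Put $N:=D_{\nu+1}(H)$, which is normal in $G$, and set $Q:=H/N$ and $\tau:=4/d\leq1/16$. Since $1+x\geq2^x$ for $0\leq x\leq1$,
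\[
P_\nu(\tau)\geq(1+\tau^\nu)^{a_\nu}\geq2^{a_\nu\tau^\nu}\geq2^{(4/3)^\nu}>12 .
\]
The numbers $\sigma_j:=6\ell_j-d(\ell_0+\dots+\ell_{j-1})$ satisfy
\[
\sum_{j\geq0}\sigma_j\tau^j=P_\nu(\tau)\Big(6-\frac{d\tau}{1-\tau}\Big)\geq P_\nu(\tau).
\]
So there is $j$ with $\sigma_j\tau^j\geq2^{-j-1}P_\nu(\tau)$, and then $\sigma_j\geq\frac12\,8^jP_\nu(\tau)$. From $\sigma_0=6$ and $\sigma_j\leq6|Q|$ we deduce that
\[
j\geq1,\qquad\sigma_j\geq2^{(4/3)^\nu},\qquad2^j\leq|Q|^{1/3}.
\]

Let $\gamma>0$ be half the least weight of a non-zero element of $S$. As $\nu$ is large, $\rk(e_N)\geq\gamma|Q|$ for all non-zero $e\in S$. Corollary~\ref{cor:new} provides a subspace of $\HH_2(N)$ of dimension at least $\sigma_j$ whose non-zero elements have rank at least $\gamma|Q|^{2/3}$. Applying Lemma~\ref{lem:upper} to a suitable subspace of it, we get
\[
2\delta(N)\geq\big\lfloor\min\{2^{(4/3)^\nu},\,\gamma|Q|^{2/3}\}\big\rfloor .
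\]
Finally, $|G:N|=|G:H||Q|$ and $\log_p|Q|=a_1+\dots+a_\nu\leq d^{\nu+1}$. Hence any positive $c<\log(4/3)/\log d$ has the required property.
\end{proof}

\subsection{} We can now deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The listed groups lie in $\mathscr{E}_n$, by the results recalled in the introduction; for $C_2$ this is immediate. Conversely, let $1\neq G\in\mathscr{E}_n$. Note that all open subgroups of $G$ lie in $\mathscr{E}_n$ as well.

\smallskip

\noindent\textit{Case 1:} $G$ is finite. Applying \eqref{equ:star} to $1\leq C_p$ gives $-n=p(1-n)$, so that $p=n=2$. Then $-2=|G|(d(G)-2)$ forces $G\cong C_2$, which is Demushkin.

\smallskip

\noindent\textit{Case 2:} $G$ is infinite. Then \eqref{equ:star} implies $d(G)\geq n$. If $d(G)=n$, then $G$ is as in (3) or (4), by \cite[Theorem~1.1]{KlSn}. If $n=1$, then $G$ is free \cite{Lu}. So suppose that $d(G)>n\geq2$. Then $\beta=d(G)-n>0$, and $\delta(H)=n-1>0$ for every open subgroup $H$.

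By Proposition~\ref{pro:two}, no open subgroup carries an essential subspace of dimension $2$. By Proposition~\ref{pro:none}, every open subgroup $H$ of sufficiently large index carries an essential class, for otherwise $n-1\geq\frac32(n-1)$. By Proposition~\ref{pro:one}, every such $H$ is an infinite Demushkin group. In particular $H\in\mathscr{E}_2\cap\mathscr{E}_n$, which forces $n=2$.

Each finite subgroup of $G$ is contained in open subgroups of arbitrarily large index, and these are torsion-free. Hence $G$ is torsion-free. By theorems of Serre, a torsion-free pro-$p$ group has the same cohomological dimension as its open subgroups \cite{Se65}, and a pro-$p$ group of finite cohomological dimension with an open Poincar\'e subgroup is itself a Poincar\'e group \cite[I.4.5]{Se}. Thus $G$ is Demushkin.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
By Propositions~\ref{pro:one} and~\ref{pro:two}, we may assume that no open subgroup carries an essential class. Let $N_0$ be an open normal subgroup of large index inside the given neighbourhood. We have $\delta(N_0)>0$, since otherwise \eqref{equ:schreier} would show that $N_0$ lies in $\mathscr{E}_1$ and is free.

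Applying Proposition~\ref{pro:none} for as long as possible, we obtain a chain $N_0>N_1>\cdots$ of open normal subgroups of $G$ with
\[
|G:N_l|=p^l\,|G:N_0|\qquad\text{and}\qquad\delta(N_l)\geq(3/2)^l\,\delta(N_0).
\]
If the chain stops at $N$, then $48\,\delta(N)^4+p\,\delta(N)\geq d(N)>\beta|G:N|$. If it does not stop, then $\delta(N_l)$ eventually exceeds a fixed positive power of $|G:N_l|$. In either case some term $N$ satisfies $\delta(N)\geq\exp((\log|G:N|)^{1/2})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
If $G$ is $p$-adic analytic, then $d(N)$ is bounded and $\beta=0$. If $G$ is virtually free or virtually Demushkin, then $d(N)-\beta|G:N|$ equals $1$ or $2$, respectively, for all small $N$. In these cases $\kappa(G)=0$.

Let $G$ be any other group. If $\beta>0$, then $\kappa(G)=\infty$ by Theorem~\ref{thm:gap}. For $\beta=0$ we recall Shalev's argument. As $G$ is not analytic, $D_i(G)\neq D_{i+1}(G)$ for all $i$, by \cite[Theorem~11.4]{DDMS}. Thus $s_i:=\log_p|G:D_i(G)|\geq i-1$. The group $D_i(G)/D_{2i}(G)$ is elementary abelian, so $d(D_i(G))\geq s_{2i}-s_i$. If $\kappa(G)<\theta<1$, then $s_{2i}\leq(1+\theta)s_i$ for all large $i$. This gives $s_{2^l}=O((1+\theta)^l)$, a contradiction.

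For sharpness, take $m\geq2$ prime to $p$. Let $G_i$ be the $i$th congruence subgroup of $\mathrm{SL}_m(k[[T]])$, and put $G:=G_1$. Each factor $G_i/G_{i+1}$ is a copy of the simple Lie algebra $\mathfrak{g}=\mathfrak{sl}_m(k)$, of dimension $g=m^2-1$, and commutators induce the Lie bracket.

Let $N$ be an open normal subgroup of $G$, let $i$ be maximal with $N\leq G_i$, and let $Y_0\neq0$ be the image of $N$ in $G_i/G_{i+1}$. Put $Y_{l+1}:=[Y_l,\mathfrak{g}]$. Since $\mathfrak{g}$ is perfect, the Jacobi identity gives $0\neq Y_1\subseteq Y_2\subseteq\cdots$. By simplicity, $Y_l=\mathfrak{g}$ for $l\geq g$. Hence $G_{i+g}\leq N$, and $G_{2(i+g)}\leq\Phi(N)$. We conclude that
\[
d(N)\leq g(i+2g)\leq\log_p|G:N|+g(2g+1).
\]
Thus $G$ is finitely generated, $\beta=0$ and $\kappa(G)\leq1$. On the other hand $d(G_i)\geq gi$, because $G_i/G_{2i}$ is elementary abelian. Therefore $\kappa(G)=1$.
\end{proof}

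\end{document}
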